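# Exact asymptotics of the chemical distance in low-intensity random interlacements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho_u$ be the norm that governs large-scale graph distances in random interlacements on $\mathbb Z^d$ at level $u$. We determine its asymptotics as $u\downarrow0$, including the constant, for every $d\ge4$. For the graph of traversed edges, $u^{1/2}\rho_u$ converges to a multiple of the Euclidean norm, and we express the multiple through constants of a single random walk. This proves a conjecture of Hernández-Torres, Procaccia and Rosenthal for $d\ge5$ and extends it to the critical dimension $d=4$, where two logarithmic corrections cancel. We also answer the isotropy question of Černý and Popov, in its original form, for all $d\ge4$.

## 1. Introduction

The random interlacement at level $u$ [Sz] is a Poisson cloud of doubly infinite random walk trajectories in $\mathbb Z^d$. Its trace $\mathcal I^u$ is connected, and there are two natural ways to measure the cost of connecting points in it. One counts trajectories: $\lceil d/2\rceil$ suffice for two points [PrT, RS], and Lacoin and Tykesson [LT] found the optimal number for $k$ points. The other counts steps. This paper determines the second cost at low intensity.

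We treat both standard graph structures on $\mathcal I^u$.

- In the **edge model**, the edges are those traversed by a trajectory. Put $\Lambda=\{0\}$.
- In the **site model**, any two neighbouring points of $\mathcal I^u$ are joined. Put $\Lambda=\{x\in\mathbb Z^d:|x|\le1\}$.

Here $|\cdot|$ is the Euclidean norm. Let $d_u$ be the graph distance, and let $[x]$ be a point of $\mathcal I^u$ nearest to $x$, chosen in a translation-covariant way. There is a deterministic norm $\rho_u$ such that
$$d_u([0],[nx])/n\to\rho_u(x)\quad\text{a.s., for }x\in\mathbb Z^d. \tag{1.1}$$
This is due to Černý and Popov [CP]; see also [DRS], and [HPR, §1] for the edge model.

### Previous results

Černý and Popov [CP, Remark 1.2] asked, for the site model, whether $\rho_u$ becomes isotropic as $u\downarrow0$.

For the edge model with $d\ge5$, Hernández-Torres, Procaccia and Rosenthal [HPR] proved
$$c\,u^{-1/2+\varepsilon}|x|\le\rho_u(x)\le Cu^{-1/2}|x|\qquad(u<u_0(\varepsilon)).$$
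They conjectured that $u^{1/2}\rho_u$ converges to a multiple of the Euclidean norm, and predicted the same power for $d=4$.

Hernández-Torres, Li, Procaccia and Shiraishi [HLPS] recently proved that $\rho_u(x)/\rho_u(e_1)\to|x|$ at a polynomial rate, again for the edge model with $d\ge5$. They list as open the asymptotics of $\rho_u(e_1)$, whose order was not known (Open Problem 1), and isotropy in dimensions three and four (Open Problem 3).

### New results

For a finite walk $w$, let $G(w)$ be the graph it generates in the model considered. Let $S$ be simple random walk, and let $D(s,t)$ be the distance from $S_s$ to $S_t$ in $G(S[s,t])$. Define
$$f(n)=E\,D(0,n),\qquad \Gamma(n)=E\operatorname{cap}(S[0,n]+\Lambda),$$
$$T=T(u)=\min\{n:u\Gamma(n)\ge1\},\qquad r(u)=\frac{\sqrt d}{2}\,\frac{f(T)}{\sqrt T}.$$
A walk of $T$ steps touches about one interlacement trajectory on average.

**Theorem 1.** *For every $d\ge4$, in both models,*
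$$\lim_{u\downarrow0}\ \sup_{|x|=1}\left|\frac{\rho_u(x)}{r(u)}-1\right|=0.$$
*In particular, the rescaled limit shape converges to the Euclidean ball.*

**Corollary 2.** *The following limits hold uniformly over $|x|=1$.*

*(a) Let $d\ge5$. In each model, $\kappa_d=\lim f(n)/n$ and $\gamma_d=\lim\Gamma(n)/n$ are positive, and*
$$\lim_{u\downarrow0}\sqrt u\,\rho_u(x)=\frac{\kappa_d}{2}\sqrt{\frac d{\gamma_d}}.$$

*(b) Let $d=4$. In the edge model, Shiraishi and Watanabe [SW] proved that $f(n)\sim\kappa_4\,n(\log n)^{-1/2}$ for some $\kappa_4>0$. In this model,*
$$\lim_{u\downarrow0}\sqrt u\,\rho_u(x)=\frac{2\sqrt2}{\pi}\,\kappa_4 .$$

The $k$-point problem of [LT] has the following metric counterpart.

**Corollary 3.** *Let $d\ge4$ and $x_1,\dots,x_k\in\mathbb Z^d$. Let $N_u(n)$ be the least number of edges in a connected subgraph of the interlacement graph containing $[nx_1],\dots,[nx_k]$. Then $N_u(n)/n$ converges in probability to a constant $s_u$. As $u\downarrow0$, $s_u/r(u)$ converges to the length of the Euclidean Steiner tree of $x_1,\dots,x_k$.*

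We obtain no rate of convergence, and the method does not apply to $d=3$.

### Idea of the proof

Measure time in units of $T$ and space in units of $\sqrt T$. A traveller following a trajectory performs a Brownian motion with covariance $I/d$. It meets new trajectories at rate one, and each offers two new directions. The expected number of routes of duration $t$ that reach distance $vt$ is therefore about $\exp(2t-dv^2t/2)$. This suggests a maximal speed of $2/\sqrt d$. One unit of time costs $f(T)$ edges, which gives $r(u)$.

For the lower bound we must exclude gains from cycles and from repeated use of a trajectory. We cut trajectories into pieces and count all connected sets of pieces that a path could use. A lemma on spanning trees with many leaves turns this count into a bound on shortcuts.

For the upper bound we embed a branching random walk in the interlacement. We explore only a strip of polylogarithmic width, which keeps the interaction with the past negligible even when $d=4$.

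The speed calculation is classical [Bi], and the block construction is in the style of [BDS]. The proof does not use the main theorems of [HPR] or [HLPS].

## 2. Preliminaries

Throughout, $d\ge4$. Constants $c,C$ never depend on $u$. Write $B(x,r)$ for Euclidean balls, $p_j$ for the transition kernel and $g=\sum_jp_j$. Let $\tau_A$ and $\tau_A^+$ be the hitting and return times of $A$. Put $e_A(x)=1_A(x)P_x(\tau_A^+=\infty)$ and $\operatorname{cap}(A)=\sum_xe_A(x)$.

We use the following standard facts [LL]. Capacity is monotone and subadditive, and $\operatorname{cap}B(0,r)\asymp r^{d-2}$. Moreover,
$$p_j\le Cj^{-d/2},\qquad g(x,y)\le C|x-y|^{2-d},\qquad P_x(\tau_A<\infty)=\sum_yg(x,y)e_A(y),$$
and $P(\operatorname{diam}S[0,n]>s\sqrt n)\le Ce^{-cs^2}$. In particular,
$$\sup_{x,y}E_x\,g(S_j,y)\le Cj^{1-d/2}. \tag{2.1}$$

**Interlacements.** The interlacement is a Poisson process of intensity $u\nu$ on trajectories modulo time shift. Let $W_A$ be the set of trajectories visiting the finite set $A$. Under $\nu|_{W_A}$, the first point visited in $A$ has measure $e_A$. Given this point, the future is a simple random walk independent of the past. The measure $\nu$ is invariant under time reversal [Sz, Theorem 1.1].

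Since $\operatorname{cap}(\{x\})g(x,x)=1$, the Markov property gives, for $F\ge0$,
$$\int\nu(dw)\sum_{t\in\mathbb Z}1_{\{w_t=x\}}F\big((w_{t+j})_{j\ge0}\big)=E_xF(S). \tag{2.2}$$
A trajectory in $W_A\cap W_U$ visits $U$ at or after its first visit to $A$, or at or before its last one. By time reversal,
$$\nu(W_A\cap W_U)\le2\sum_{x,y}e_A(x)g(x,y)e_U(y). \tag{2.3}$$

**Quoted results.** Besides (1.1), Theorem 1 uses three substantial results from the literature.

**(Q1) Capacity.** For $d\ge5$, $\Gamma(n)\sim\gamma_dn$ with $\gamma_d>0$, by subadditivity and [JO]. For $d=4$, $\Gamma(n)\sim\frac{\pi^2}{8}n/\log n$ in both models ([ASS, Corollary 1.4] and [AOSS, Proposition 1.8]).

**(Q2) Decoupling.** Let $r\ge1$, $\eta\in(0,1)$ and $s=|x-x'|_\infty\ge10r$. If $F,F'$ are increasing events determined by the graph in $B(x,3r)$ and $B(x',3r)$ respectively, then
$$P^u(F\cap F')\le P^{(1+\eta)u}(F)\,P^{(1+\eta)u}(F')+Cs^de^{-c\eta^2us^{d-2}}.$$
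This is [PoT, Theorem 1.1]; see [HPR, §2] for the edge formulation.

**(Q3) Crude connectivity.** There is $C_0$ such that, for small $u$ and all $R\ge u^{-C_0}$, the following has probability at least $1-\exp(-R^{1/C_0})$. The set $\mathcal I^u\cap B(0,R)$ is nonempty, and any two of its points are joined by traversed edges inside $B(0,C_0R)$. The connectivity assertion is a weak form of [DPR, Proposition 4.1], whose proof is carried out for traversed edges. Nonemptiness follows from $P(\mathcal I^u\cap A=\emptyset)=e^{-u\operatorname{cap}(A)}$.

**Scales.** Put $K=uT^{d/2-1}$. This is the order of the number of trajectories visiting a ball of radius $\sqrt T$. By (Q1), as $u\downarrow0$,
$$u\Gamma(\lfloor sT\rfloor)\to s\quad(s>0),\qquad\log T\sim\log(1/u),\qquad c\log T\le K\le T^d. \tag{2.4}$$

**Contacts and labels.** Two points are *in contact* if their difference lies in $\Lambda$. Two sets are in contact if they contain such a pair of points.

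Consider a path in a graph generated by a family of walks. Label each of its edges (edge model) or vertices (site model) by a member of the family containing it. The path splits into edge-disjoint maximal *stretches* of constant label. A stretch labelled $\sigma$ is a path in $G(\sigma)$, and its last vertex is in contact with the first vertex of the next stretch.

Brownian motion in $d\ge4$ has no double points, and two independent Brownian paths are disjoint at positive times [MP, Chapter 9]. By Donsker's theorem, for fixed $m$ and $\eta>0$,
$$P\big(S_i,S_j\text{ are in contact for some }i,j\le mn\text{ with }|i-j|\ge\eta n\big)\to0. \tag{2.5}$$

## 3. Estimates for one or two walks

Let $Y(a,b)=\max_{a\le s\le t\le b}D(s,t)$.

**Lemma 3.1.** *As $n\to\infty$, $f(\lfloor sn\rfloor)/f(n)\to s$ for every $s>0$. Both $D(0,n)/f(n)$ and $Y(0,n)/f(n)$ tend to $1$ in probability.*

For the edge model, laws of large numbers of this kind are known [Cr, CS]. The proof below covers both models. It borrows the interval maximum, its tail bound and the use of record scales from [Sh, §2].

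*Proof.* Both $D$ and $Y$ are subadditive under concatenation of intervals. The function $\mu(n)=EY(0,n)$ is nondecreasing, and $\mu(n)\ge f(n)\ge c\sqrt n$.

Restart the walk each time that $Y$, measured from the previous restart, reaches $2\mu(n)$. The waiting times are independent, and each is at most $n$ with probability at most $1/2$. Thus $P(Y(0,n)>j(2\mu(n)+1))\le2^{-j}$, and so $\|Y(0,n)\|_4\le C\mu(n)$.

Split $[0,mn]$ into $m$ blocks of length $n$, with associated variables $D_i,Y_i$. Since $Y(0,mn)\le\sum D_i+2\max Y_i$,
$$\mu(mn)\le mf(n)+Cm^{1/4}\mu(n). \tag{3.1}$$

Now fix $m$ and $\eta\le1$, and work outside the event in (2.5). Label a path from $S_0$ to $S_{mn}$ by blocks. The labels of its stretches move from $1$ to $m$ by steps $\pm1$. Hence each block has a stretch joining a point visited in its first $\eta n$ steps to one visited in its last $\eta n$ steps. The length of that stretch is at least $D_i$ minus the values of $Y$ on these two end intervals. Using Cauchy–Schwarz on the exceptional event, we get
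$$f(mn)\ge mf(n)-2m\mu(\lceil\eta n\rceil)-o(\mu(n)). \tag{3.2}$$

Fix a large integer $M$. Call $k$ a *record* if $j=k$ maximises $M^{-j/3}\mu(M^j)$ over $j\le k$. There are infinitely many records, because $\mu(n)\ge c\sqrt n$. For a record $k$, (3.1) gives $Mf(M^{k-1})\ge\mu(M^k)/2$. Apply (3.2) with $n=M^{k-1}$, $m=M^2$ and $\eta=M^{-5}$. For large $k$ it gives
$$\mu(M^{k+1})\ge(M/2-3)\mu(M^k)\ge M^{1/3}\mu(M^k).$$
So $k+1$ is a record. Hence all large $k$ are records, and
$$\mu(n')\le C(n'/n)^{1/3}\mu(n)\qquad(1\le n'\le n).$$

Letting $\eta\downarrow0$ in (3.2) now gives $f(mn)=mf(n)+o(\mu(n))$. By (3.1), for large $n$,
$$\mu(mn)\le f(mn)+Cm^{-1/12}\mu(mn).$$
Since $m$ is arbitrary and $f(n)\ge f(n+j)-j$, we obtain $f\sim\mu$. Consequently $\mu(mn)\sim m\mu(n)$, and monotonicity gives the first assertion.

Finally, $Y(0,mn)\le\sum Y_i$, and this sum has mean $m\mu(n)$ and variance at most $Cm\mu(n)^2$. Letting $n$ and then $m$ tend to infinity shows that $E(Y(0,n)/f(n)-1)_+\to0$. Since $D\le Y$ and $ED(0,n)=f(n)$, both ratios converge to $1$ in $L^1$. ∎

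**Lemma 3.2.** *(a) $\operatorname{cap}(S[0,n]+\Lambda)/\Gamma(n)\to1$ in probability.*

*(b) Let $S'$ be an independent walk. For each $\varepsilon>0$ and all large $n$, the Minkowski sum satisfies*
$$P\big(\#(S[0,n]+\Lambda-S'[0,n])>(1+\varepsilon)n\Gamma(n)\big)\le e^{-(\log n)^2}.$$

*Proof.* Put $m=\lfloor n/\log^{10}n\rfloor$ and $m'=\lfloor n/\log^5n\rfloor$. Cover $S[0,n]$ by $\lceil n/m\rceil$ consecutive blocks of $m$ steps, and let $A_i$ be their ranges plus $\Lambda$. By (Q1), $\lceil n/m\rceil\Gamma(m)\sim\Gamma(n)$.

(a) The sum $\sum_i\operatorname{cap}(A_i)$ has mean $(1+o(1))\Gamma(n)$ and variance at most $Cnm=o(\Gamma(n)^2)$. It exceeds $\operatorname{cap}(S[0,n]+\Lambda)$ by a nonnegative variable of mean $o(\Gamma(n))$.

(b) For a finite set $A$, decomposing at the last visit to $A$ up to time $m'$ gives
$$E\,\#(A-S'[0,m'])=\sum_xP_x(\tau_A\le m')=\sum_{y\in A}\sum_{j=0}^{m'}P_y(\tau_A^+>j).$$
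Since $P_y(j<\tau_A^+<\infty)\le C\,\#A/(j+1)$, this is at most $(m'+1)\operatorname{cap}(A)+C(\#A)^2\log n$.

Cover $S'[0,n]$ by blocks $A'_j$ of $m'$ steps. The cardinality in (b) is at most $Z=\sum_{i,j}\#(A_i-A'_j)$, and the preceding bound gives $EZ\le(1+o(1))n\Gamma(n)$.

The variable $Z$ is a function of the independent increment sequences of the blocks. Changing one block of $S$ changes $Z$ by at most $Cnm$, and changing one block of $S'$ changes it by at most $Cnm'$. The squares of these bounds sum to at most $Cn^3m'$. As $\Gamma(n)\ge cn/\log n$, the bounded differences inequality bounds the probability by $\exp(-c\varepsilon^2\log^3n)$. ∎

## 4. The lower bound

Fix $\varepsilon\in(0,1/100)$, and then fix $\delta>0$ sufficiently small in terms of $\varepsilon$. Put
$$\ell=\lfloor\delta T\rfloor,\qquad L=\sqrt{KT},\qquad n=\Big\lfloor(1-5\varepsilon)\frac{\sqrt{dK}}{2\delta}\Big\rfloor .$$
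"With high probability" refers to $u\downarrow0$. We first prove a finite-size estimate.

**Proposition 4.1.** *With high probability, every path in the interlacement graph that starts at some $y\in B(0,L)$ and reaches distance $L$ from $y$ has length at least $(1-80\varepsilon)r(u)L$.*

### 4.1 Counting pieces

Cut each trajectory into *pieces* of $\ell$ steps, using an independent uniform phase modulo $\ell$. A piece is identified by its trajectory and its time interval. Its predecessor and successor on the trajectory are denoted $\sigma^-$ and $\sigma^+$.

A *run* is a finite sequence of consecutive pieces. Two runs are *separated* if they lie on different trajectories, or if at least one piece lies between them. The maximal runs of any finite set of pieces are pairwise separated.

**Lemma 4.2.** *Let $w_1,\dots,w_k$ be lattice paths whose lengths $|w_i|$ are positive multiples of $\ell$. The expected number of $k$-tuples of pairwise separated runs tracing $w_1,\dots,w_k$ is at most*
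$$\big(u/\ell+Ck\ell^{-d/2}\big)^k\prod_i(2d)^{-|w_i|}.$$

*Proof.* Specify which runs share a trajectory, and in what order. Apply the multivariate Mecke formula to the distinct trajectories, and (2.2) to each of them.

Every run contributes $(2d)^{-|w_i|}$. The first run on a trajectory contributes a further $u/\ell$, where $1/\ell$ comes from the phase. Every other run contributes a further $\sum_{j\ge1}p_{j\ell}(x,y)\le C\ell^{-d/2}$, where $y$ is its start and $x$ is the end of the preceding run.

The specification is determined by naming, for each run, either the preceding run or none. Summing over these choices proves the bound. ∎

Set $q=u/\ell+Cn\ell^{-d/2}$. Since $n\ell^{1-d/2}/u=O_\delta(K^{-1/2})$, we have $q\sim u/\ell$. Hence $q\ell\Gamma(\ell)\to\delta$.

Let $\mathcal P$ be the set of pieces meeting $B(0,3L)$. Make it a graph by joining distinct pieces that are in contact. A path of diameter at most $L$ has at most $CL^d$ translates meeting $B(0,3L)$. Put $Q=CqL^d$. Then $Q=O_\delta(K^{1+d/2})$, which is polynomial in $n$.

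Let $\mathcal T$ be the event that both of the following hold:

- every piece in $\mathcal P$ has diameter at most $L$;
- $q\,\#(\sigma+\Lambda-\sigma')\le(1+\varepsilon)\delta$ for all distinct, nonconsecutive $\sigma,\sigma'\in\mathcal P$.

Lemma 4.2 with $k=1,2$, the diameter tail bound and Lemma 3.2(b) give
$$P(\mathcal T^c)\le CQe^{-cK}+Q^2e^{-(\log\ell)^2}\to0.$$

A *pattern* specifies the lengths of $k\le n$ runs, a root piece, and $k-1$ pairs of pieces that link the runs into a tree. A *realisation* is a tuple of pairwise separated runs in $\mathcal P$, of these lengths, in which the specified pairs are in contact. For any function $\Phi\ge0$ of the increments of the runs,
$$E\Big[1_{\mathcal T}\sum_{\text{realisations}}\Phi\Big]\le Q\,\big((1+\varepsilon)\delta\big)^{k-1}\,E\,\Phi(k\text{ independent walks}). \tag{4.1}$$
To see this, apply Lemma 4.2, fix all increments, and sum over the starting points from the leaves of the tree to its root. Exactly $\#(\sigma+\Lambda-\sigma')$ translates of $\sigma'$ are in contact with $\sigma$. On $\mathcal T$, each nonroot run therefore contributes at most $(1+\varepsilon)\delta$, and the root run at most $Q$.

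Call a piece $\sigma$ *regular* if every path in $G(\sigma)$ from a point in contact with $\sigma^-$ to a point in contact with $\sigma^+$ has length at least $(1-\varepsilon)f(\ell)$. Let $\chi$ be the probability that the middle piece of a walk of $3\ell$ steps is irregular.

We have $\chi\to0$. Indeed, by (2.5) the contact points lie in the first and last $\eta\ell$ steps of the piece with high probability. By Lemma 3.1 and the triangle inequality, their distance is then at least $(1-3\eta)f(\ell)$ with high probability.

A piece $\sigma$ is *interior* to a set $\mathcal S$ if $\sigma^-,\sigma,\sigma^+\in\mathcal S$.

**Lemma 4.3.** *With high probability, every connected set $\mathcal S\subset\mathcal P$ of at most $n$ pieces has the following properties.*

1. *The union of its pieces has diameter less than $L$.*
2. *It has at most $\varepsilon n$ maximal runs.*
3. *It has at most $\varepsilon n$ irregular interior pieces.*

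*Proof.* (1) Suppose that $y,z$ lie in the union and $|z-y|\ge L$. Take a shortest chain $\sigma_1,\dots,\sigma_j$ in $\mathcal S$ with $y\in\sigma_1$ and $z\in\sigma_j$. It is an induced path, so each of its maximal runs is an interval of the chain, read forwards or backwards. With $k$ runs there are at most $\binom{j-1}{k-1}2^k$ patterns.

Choose points $y_0=y$ and $y_j=z$, and for $0<i<j$ a point $y_i\in\sigma_i$ in contact with $\sigma_{i+1}$. When these two pieces are consecutive, choose their common endpoint. If $\sigma_i$ is interior to a run of the chain, then $y_i-y_{i-1}$ is its increment, with a sign given by the pattern. For the other pieces, of which there are at most $2k$, we have $|y_i-y_{i-1}|\le\operatorname{diam}\sigma_i+1$.

There is a fixed finite set of unit vectors, one of which, $e$, satisfies $e\cdot(z-y)\ge(1-\varepsilon)L$. Let $\theta=2\sqrt{d/T}$. For small $\delta$ and $u$,
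$$Ee^{\theta e\cdot S_\ell}\le e^{2(1+\varepsilon)\delta},\qquad Ee^{\theta(\operatorname{diam}S[0,\ell]+1)}\le1+\varepsilon.$$
Let $\Phi$ be the product of the corresponding exponential weights of the pieces. Then $\Phi\ge e^{\theta e\cdot(z-y)}\ge e^{2(1-\varepsilon)\sqrt{dK}}$. By (4.1), the expected total weight of all chains on $\mathcal T$ is at most
$$Q\sum_{j\le n}e^{2(1+\varepsilon)\delta j}\sum_k\binom{j-1}{k-1}2^k(1+\varepsilon)^{2k}\big((1+\varepsilon)\delta\big)^{k-1}\le3Qn\,e^{4(1+\varepsilon)^3\delta n}.$$
The last exponent is at most $2(1-2\varepsilon)\sqrt{dK}$. By Markov's inequality, the probability that $\mathcal T$ holds and (1) fails is at most $C_\varepsilon Qn\,e^{-2\varepsilon\sqrt{dK}}\to0$.

(2) Choose a spanning tree of $\mathcal S$ containing all edges between consecutive pieces. Encode it as a rooted plane tree, with each edge marked "successor", "predecessor" or "other". This determines a pattern, and there are at most $12^n$ such encodings. By (4.1), the probability of failure on $\mathcal T$ is at most $Q\,12^n(2\delta)^{\varepsilon n-1}$. This tends to zero if $12(2\delta)^\varepsilon\le1/2$.

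(3) Among more than $\varepsilon n$ interior pieces, at least $\varepsilon n/3$ have disjoint triples $(\sigma^-,\sigma,\sigma^+)$. For independent walks, the regularity events of these pieces are independent. So (4.1) bounds the probability of failure on $\mathcal T$ by $Q\,12^n2^n\chi^{\varepsilon n/3}\to0$. ∎

### 4.2 Excluding shortcuts

The next lemma is a simple version of known results on spanning trees with many leaves; compare [KW].

**Lemma 4.4.** *A finite connected simple graph with $s$ vertices of degree at least three has a spanning tree with at least $s/10$ leaves.*

*Proof.* Assume $s>0$, and take a spanning tree $F$ with the largest possible number $b$ of leaves. Call a vertex special if its $F$-degree is not two. There are at most $2b$ special vertices, and their $F$-degrees sum to at most $4b$. Hence at most $10b$ vertices lie within $F$-distance two of a special vertex.

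Suppose some other vertex $v$ has an edge $vw$ outside $F$. Let $v,v_1,v_2$ be the first vertices of the path in $F$ from $v$ to $w$. Replace the edge $v_1v_2$ by $vw$. If $w\ne v_2$, this creates two leaves and destroys at most one. If $w=v_2$, it creates one leaf and destroys none. Both cases contradict maximality, so $s\le10b$. ∎

*Proof of Proposition 4.1.* Work on the event of Lemma 4.3. Stop the path when it first reaches distance $L$ from its start, and label it by pieces. The labels form a connected subset of $\mathcal P$, so by (1) there are more than $n$ of them. Truncate the path so that its set $\mathcal S$ of labels has exactly $n$ elements. By (2), $\mathcal S$ has $k\le\varepsilon n$ maximal runs.

Suppose a spanning tree of $\mathcal S$ has $b$ leaves. At least $b-2k$ of them are interior pieces. Delete at least half of the interior leaves, no two of them consecutive. The remaining set is connected, and each deletion adds one maximal run. It therefore has at least $k+(b-2k)/2=b/2$ maximal runs.

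By (2) applied to this smaller set, $b\le2\varepsilon n$. Lemma 4.4 now shows that at most $20\varepsilon n$ pieces have degree at least three in $\mathcal S$.

Call a piece *plain* if it is interior, regular and of degree two in $\mathcal S$. At most $23\varepsilon n$ pieces of $\mathcal S$ are not plain. Every maximal run of plain pieces is preceded by one of these, so there are at most $23\varepsilon n$ such runs.

The labels of successive stretches form a walk on $\mathcal S$ that visits every element. Say that $\sigma$ is *crossed* if this walk contains $\sigma^-,\sigma,\sigma^+$, or its reverse, as consecutive terms.

Each maximal run of plain pieces has at most two uncrossed members. Otherwise there would be a piece strictly between its first and last uncrossed members. Since plain pieces have degree two, the walk could not visit both that piece and the predecessor of the run.

Thus at least $(1-69\varepsilon)n$ regular pieces are crossed. Each supplies a separate stretch of length at least $(1-\varepsilon)f(\ell)$. By Lemma 3.1, $nf(\ell)\sim(1-5\varepsilon)r(u)L$, and the proposition follows. ∎

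### 4.3 Passing to infinite volume

Call a path $(s,\alpha)$-*fast* if it ends on first reaching distance $s$ from its start and has length less than $\alpha s$. For a large fixed $m\ge4$ and a large constant $C_1=C_1(d)$, define
$$m_k=m2^k,\qquad L_0=L,\qquad L_{k+1}=m_kL_k,\qquad u_k=u(1-\varepsilon+\varepsilon2^{-k}),$$
$$\alpha_0=(1-80\varepsilon)r(u),\qquad\alpha_{k+1}=\alpha_k\big(1-C_1/m_k-1/L_k\big).$$
For $m$ large and $u$ small, $\inf_k\alpha_k\ge(1-\varepsilon)\alpha_0$.

Let $F_k(x)$ be the increasing event that an $(L_k,\alpha_k)$-fast path starts in $B(x,L_k)$. Put $\pi_k=P^{u_k}(F_k(0))$. Proposition 4.1 shows that $\pi_0\to0$ as $u\downarrow0$.

Cover $B(0,3L_{k+1})$ by at most $Cm_k^d$ balls of radius $L_k$ with lattice centres. We claim that $F_{k+1}(0)$ implies $F_k(x)\cap F_k(x')$ for two centres with $|x-x'|_\infty\ge10L_k$.

Suppose not, and take a path witnessing $F_{k+1}(0)$. All its $(L_k,\alpha_k)$-fast subpaths lie in one ball of radius $CL_k$. Remove the portion between the first and last visits to this ball. At most two paths remain. They have no fast subpath, and their displacements sum to at least $L_{k+1}-2CL_k$. Cutting them at successive exits from balls of radius $L_k$ shows that their total length is at least
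$$\alpha_kL_k\Big(\frac{L_{k+1}-2CL_k}{L_k+1}-2\Big)\ge\alpha_{k+1}L_{k+1}.$$
This contradiction proves the claim.

By (Q2) and monotonicity in the level,
$$\pi_{k+1}\le Cm_k^{2d}\Big(\pi_k^2+L_{k+1}^d\exp\big(-c\varepsilon^24^{-k}uL_k^{d-2}\big)\Big).$$
We have $uL^{d-2}=K^{d/2}\ge K^2$, $\log L\le CK$ and $L_k/L\ge4^k$. So for small $u$, the second term in parentheses is at most $e^{-K4^k}$ for all $k$. Choose $\zeta>0$ small in terms of $m$ and $d$. For all small $u$, induction gives $\pi_k\le\zeta2^{-2dk}$.

By monotonicity, $P^{(1-\varepsilon)u}(F_k(0))\to0$ as $k\to\infty$. Apply (1.1) along integers $n_k$ with $n_k|x|/L_k\to1+\varepsilon$. This yields
$$\rho_{(1-\varepsilon)u}(x)\ge\frac{1-\varepsilon}{1+\varepsilon}(1-80\varepsilon)\,r(u)|x|$$
for all $x\in\mathbb Z^d$, and hence for all $x\in\mathbb R^d$. By (Q1) and Lemma 3.1, $r((1-\varepsilon)u)/r(u)\to(1-\varepsilon)^{-1/2}$. Letting $\varepsilon\downarrow0$ proves the lower bound in Theorem 1.

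## 5. The upper bound

Parameters in this section are chosen afresh. Fix $0<v<2/\sqrt d$ and $p>0$ with $3p^{1/4}\le\exp(-1)$. Let $\mathbf e,\mathbf e'$ be orthogonal unit vectors. All estimates will be uniform in these vectors.

### 5.1 A branching random walk

Given $0\le a<t$, consider the following branching process. An individual at $z\in\mathbb R^d$ samples two Brownian motions $\beta^\pm$ with covariance $I/d$ and two rate-one Poisson processes $\Pi^\pm$ on $[a,t]$, all independent. For each $s\in\Pi^\pm$ it has a child at $z+\beta^\pm(s)$, with *delay* $s$. Delays add along lines of descent.

Take $t=m/2$ for a large integer $m$, so that $vt\ge3$. First let $a=0$. The expected number of individuals in generation $m$ with total delay in $[t-1,t]$ is
$$2^m\,\frac{t^m-(t-1)^m}{m!}=\exp(2t-o(t)).$$
Given the delays along a line of descent, with sum $s$, the displacement is Gaussian with covariance $sI/d$.

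Call the balls $B(vt\mathbf e\pm3\mathbf e',1/2)$ the *targets*. Start from any point of $B(0,1)$. The expected number of individuals of generation $m$ in a given target, with total delay at most $t$, is then at least
$$\exp\big((2-dv^2/2)t-o(t)\big).$$
Fix any $m$ large enough that this exceeds $3$. Then fix $a>0$ so small that the expectation remains at least $2$, uniformly in the starting point.

Generation sizes have finite variance. We can therefore choose $N\ge4/p$, and then $M$, with the following property. From any $N$ ancestors in $B(0,1)$, with probability at least $1-p/4$:

- **(B1)** each target contains at least $N$ individuals of generation $m$ with total delay at most $t$;
- **(B2)** generations $0,\dots,m-1$ contain at most $M$ individuals in total, and their Brownian paths up to time $t$ stay in $B(0,M-1)$.

These parameters are now fixed, and constants may depend on them. We will take $\delta$ small and then $u$ small. Put $\ell=\lfloor\delta T\rfloor$ and $h=\lceil\log^2T\rceil$.

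### 5.2 The exploration

Give the interlacement trajectories independent uniform marks. We build a list of finite sets $U_1,U_2,\dots$. The *cell* of $U_i$ is
$$V_i=W_{U_i}\setminus\bigcup_{j<i}W_{U_j}.$$
Call $U_i$ *good* if
$$\operatorname{diam}U_i\le\delta^{1/3}\sqrt T,\qquad u\operatorname{cap}(U_i)\le\delta+\delta^2,\qquad u\nu(V_i)\ge\delta-\delta^2.$$
Only good sets will be appended to the list. When we append a set, we reveal only whether its cell contains an interlacement trajectory. If it does, the set is a *particle*. Its *position* is a chosen point of the set, divided by $\sqrt T$.

To *activate* a particle is to reveal the trajectory with the least mark in its cell. Each new cell is determined by earlier information and is disjoint from the earlier cells. By induction, the following therefore holds conditionally on everything revealed.

- The process outside the listed cells is Poisson with its original intensity.
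- The least-mark trajectories of the unactivated particles have laws $\nu(\cdot\mid V_i)$. They are independent of each other and of that Poisson process.

**Children.** Suppose that activating $U$ reveals $w$. Let $X^+$ be $w$ read forwards from its first visit to $U$. Let $X^-$ be $w$ read backwards from its last visit to $U$. We propose the sets
$$U_k^\pm=X^\pm[(k-1)\ell,k\ell]+\Lambda,\qquad a\le(k-1)\delta,\quad k\delta\le t.$$
The sets with sign $+$ come first, and each sign is taken in order of increasing $k$. If the sets are appended, those that become particles are the *children* of $U$.

The *core* of $U_k^\pm$ is $X^\pm[(k-1)\ell,k\ell]$. Its *cost* is $1+Y(0,k\ell)$, computed along $X^\pm$. Every vertex of the core is within this graph distance of the parent's core. If the parent is one of the initial sets below, which have no core, the same holds with a point of $\mathcal I^u$ in that set.

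**The strip.** Let $n$ be an integer, to be chosen later. The *sites* are the pairs $(i,j)$ with $0\le i\le n$, $|j|\le h$ and $i+j$ even. Their centres are $z_{ij}=ivt\,\mathbf e+3j\,\mathbf e'$. For any site $(i,j)$, (2.4) gives
$$\frac1K\sum_{(i',j')\ne(i,j)}|z_{ij}-z_{i'j'}|^{2-d}\le\frac{C\log h}{K}\to0, \tag{5.1}$$
uniformly in $n$.

**Seeding.** There is a deterministic set $U_0$ with $u\operatorname{cap}(U_0)\to\delta$ and diameter $O(u^{-1/(d-2)})=o(\sqrt T)$. To obtain it, add the points of a ball one at a time. Each point raises the capacity by at most one.

Fix $\lceil3N/\delta\rceil$ distinct points $y$ of $B(0,1/2)\subset\mathbb R^d$. For each site $(0,j)$ and each such $y$, append a translate of $U_0$ containing a lattice point nearest to $\sqrt T(z_{0j}+y)$. By (2.3) and (5.1), all these sets are good when $u$ is small.

The number of particles obtained at $(0,j)$ is a sum of independent indicators with mean at least $2N$. By Chebyshev's inequality, it is at least $N$ with probability at least $1-p/2$. In that case call the site *occupied*, and choose $N$ of these particles as its *seeds*. Otherwise call the site *closed*.

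**Trials.** Process the sites with $i<n$ in order of increasing $i$. At an occupied site $(i,j)$, activate the seeds, then their children, and so on through generation $m-1$. Abandon the trial, without appending the sets currently proposed, in any of these cases:

- a proposed set is not good;
- a proposed set is not contained in $B(\sqrt Tz_{ij},M\sqrt T)$;
- more than $M$ activations would be needed.

The trial *succeeds* if it is not abandoned and each ball $B(z_{i+1,j\pm1},1)$ contains the positions of $N$ particles of generation $m$ whose total cost from a seed is at most $(t+1)f(T)$. These particles are unactivated. They become the seeds of $(i+1,j\pm1)$, provided that site lies in the strip and is not already occupied. If the trial fails, call $(i,j)$ closed.

Let $A_{ij}$ be the union of the sets appended on behalf of the site $(i,j)$. By construction, at all times,
$$A_{ij}\subset B(\sqrt Tz_{ij},M\sqrt T),\qquad u\operatorname{cap}(A_{ij})\le4N+4tM. \tag{5.2}$$

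### 5.3 One activation

**Lemma 5.1.** *Let $\eta>0$, and take $\delta$ and then $u$ sufficiently small. Conditionally on any past, the activation of a particle at position $z$ can be coupled with $(\beta^\pm,\Pi^\pm)$ so that the following hold with probability at least $1-\eta$.*

1. *All proposed sets are good.*
2. *$|T^{-1/2}X^\pm_{\lfloor sT\rfloor}-z-\beta^\pm(s)|\le\eta$ for all $s\le t$.*
3. *The proposed sets with nonempty cells correspond bijectively to the points of $\Pi^\pm$. The set corresponding to $s\in\Pi^\pm$ has position within $\eta$ of $z+\beta^\pm(s)$ and cost at most $(s+\eta)f(T)$.*

*Proof.* Let $U$ be the particle and $V$ its cell. Since $U$ is good, $\nu(\cdot\mid V)$ is within total variation distance $2\delta$ of $\nu(\cdot\mid W_U)$. We may therefore use the latter law. Under it, each of $X^+$ and $X^-$ is a simple random walk started in $U$; for $X^-$ this follows from time reversal.

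In Steps 1 and 2, $\delta$ is fixed and $u\downarrow0$. All estimates are uniform in the past.

*Step 1: the two walks are asymptotically independent.* Let $\lambda$ be the time between the first and last visits to $U$. By (2.1), for each $s>0$,
$$P(\lambda\ge sT)\le C_sT^{1-d/2}\operatorname{cap}(U)\le C_s/K\to0.$$
The path $(X^-_{\lambda+j})_{j\ge0}$ is the reversed past at the first visit. It is therefore independent of the increments of $X^+$. Since $\lambda/T\to0$ in probability, its rescaled increment process is asymptotic to that of $X^-$, uniformly on compact time intervals. Hence the rescaled increment processes of $X^\pm$ converge jointly to independent Brownian motions $\beta^\pm$.

*Step 2: the cells have the right mass.* By Lemma 3.2(a) and (2.4), in probability,
$$u\operatorname{cap}(U_k^\pm)\to\delta,\qquad u\operatorname{cap}\Big(\bigcup_{k'\le k}U_{k'}^\pm\Big)-u\operatorname{cap}\Big(\bigcup_{k'<k}U_{k'}^\pm\Big)\to\delta.$$
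The second expression is the $u\nu$-mass of the trajectories that visit $U_k^\pm$ but no earlier proposed set of the same sign. It remains to bound two overlaps.

First consider the sets of the opposite sign. The paths $\beta^+[a,t]$ and $\beta^-[a,t]$ are almost surely at positive distance. By Step 1 and (2.3), $u\nu(W_{U_k^+}\cap W_{U_{k'}^-})$ is $O(1/K)$ in probability.

Next consider the sets already listed. The set $U_k^\pm$ is translated by the position of $X^\pm$ at time $(k-1)\ell\ge aT/2$, and this position is independent of its shape. So (2.1), (2.3) and (5.2) give, for each site,
$$E\,u\nu(W_{A_{ij}}\cap W_{U_k^\pm})\le Cu\operatorname{cap}(A_{ij})\,\Gamma(\ell)\,T^{1-d/2}\le C/K. \tag{5.3}$$
For large $M'$, with probability arbitrarily close to one, $U_k^\pm\subset B(\sqrt Tz,M'\sqrt T)$ and $u\operatorname{cap}(U_k^\pm)\le1$. Use (5.3) for the boundedly many sites with $|z_{ij}-z|\le2(M+M')$. On the event just described, (2.3), (5.1) and (5.2) bound the total contribution of all other sites by $C(\log h)/K$.

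Thus the $u\nu$-mass of every proposed cell tends to $\delta$ in probability.

*Step 3: the coupling.* The diameter condition fails for some proposed set with probability at most $C\delta^{-1}\exp(-c\delta^{-1/3})$. Together with Step 2, this gives (1). Step 1 and the bound on $\operatorname{diam}U$ give a coupling satisfying (2). By Lemma 3.1, the cost of $U_k^\pm$ divided by $f(T)$ tends to $k\delta$ in probability.

Given the trajectory, and on the event (1), the proposed cells are independently nonempty with probabilities $\delta+O(\delta^2)$. Couple these indicators with the numbers of points of $\Pi^\pm$ in the intervals $((k-1)\delta,k\delta]$. There are $O(1/\delta)$ intervals, and they cover $[a,t]$ up to length $2\delta$. So this coupling fails with probability $O(\delta)$. Uniform continuity of $\beta^\pm$ now gives (3) for small $\delta$. ∎

Choose $\eta$ with $M\eta\le p/4$ and $(m+1)\eta\le1/4$. Apply the lemma successively to the activations of a trial. If all the couplings succeed and the branching process, centred at $z_{ij}$, satisfies (B1) and (B2), then the trial succeeds. Hence every trial fails with conditional probability at most $p/2$.

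### 5.4 Conclusion

A site can be closed by seeding or by its trial. Successive conditioning shows that any given $k$ sites are all closed with probability at most $p^k$.

Call a site *reached* if $i=0$, or if it has a reached predecessor that is not closed. Every reached site with $i\ge1$ is occupied.

Suppose no site with $i=n$ is reached. The contour argument for oriented percolation [Du, §10] then gives a self-avoiding dual path across the strip, of some length $k\ge h$. At least half of its edges separate a reached site from an unreached successor. The path thus determines at least $k/4$ closed sites. There are at most $Cn3^k$ such paths, so this event has probability at most
$$Cn\sum_{k\ge h}3^kp^{k/4}\le Cn\exp(-h).$$

Now set $R=\lceil u^{-C_0}\rceil+T$ and $n=R^d$. Let $x$ be a lattice point nearest to $nvt\sqrt T\,\mathbf e$. If some site with $i=n$ is reached, following its seeds back to the initial sets gives points
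$$y\in\mathcal I^u\cap B(0,R),\qquad y'\in\mathcal I^u\cap B(x,R),\qquad d_u(y,y')\le n(t+1)f(T).$$
By (Q3), we can join $[0]$ to $y$ and $y'$ to $[x]$ in at most $CR^d$ steps, except with probability $2\exp(-R^{1/C_0})$.

Applying (Q3) at all larger scales also gives the crude bound
$$\|d_u([0],[x'])\|_2\le C|x'|^d\qquad(|x'|\ge R). \tag{5.4}$$
Both $n$ and $|x|$ are polynomial in $T$, while the exceptional probabilities above decay faster than every power of $T$. By Cauchy–Schwarz,
$$E\,d_u([0],[x])\le n(t+1)f(T)+CR^d.$$

The triangle inequality, stationarity and Fatou's lemma give $\rho_u(x')\le E\,d_u([0],[x'])$ for every lattice point $x'$. With (5.4), this shows that $\rho_u\le CR^d$ on the unit ball. So rounding to $x$ costs at most $CR^d$. Since $R^d=n=o(nf(T))$,
$$\limsup_{u\downarrow0}\ \sup_{|\mathbf e|=1}\frac{\rho_u(\mathbf e)\sqrt T}{f(T)}\le\frac{t+1}{vt}.$$
Let $t\to\infty$ and then $v\uparrow2/\sqrt d$. This completes the proof of Theorem 1. ∎

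## 6. Proofs of the corollaries

*Proof of Corollary 2.* (a) The limit $\kappa_d$ exists by subadditivity. To see that it is positive, note that $S[0,j]$ and $S[j+b,\infty)$ are in contact with probability at most $C\sum_{k\ge b}k^{1-d/2}$. Since $d\ge5$, we can fix $b$ so that this is at most $1/2$.

Call a multiple $j$ of $b$, with $j+b\le n$, *separating* if there is no such contact. A path from $S_0$ to $S_n$ in $G(S[0,n])$ meets $S[j,j+b]$ for every separating $j$. No vertex lies in three of these sets. Hence $f(n)\ge cn$.

By (Q1), $T\sim1/(\gamma_du)$. Substituting this into $r(u)$ gives (a).

(b) By (Q1), $T/\log T\sim8/(\pi^2u)$. Therefore
$$r(u)\sim\kappa_4\sqrt{T/\log T}\sim\frac{2\sqrt2\,\kappa_4}{\pi\sqrt u}.\qquad∎$$

*Proof of Corollary 3.* Fix $u$. We use [CP, Theorem 1.3] (see [HPR, §1] for the edge model). Given $0\in\mathcal I^u$, all points of $\mathcal I^u\cap B(0,s)$ are within graph distance $C_us$ of $0$, except with stretched-exponentially small probability in $s$.

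Combine this, through a union bound, with (1.1) on a finite net. For every $A>0$ we obtain
$$\frac1n\sup_{y,z\in\mathcal I^u\cap B(0,An)}|d_u(y,z)-\rho_u(y-z)|\to0\quad\text{in probability.}$$
A smallest connecting subgraph has $O(n)$ edges and is a tree made of at most $2k$ geodesics. Conversely, any tree of line segments joining the $nx_i$ can be followed by geodesics between the points of $\mathcal I^u$ nearest to its vertices. Thus $N_u(n)/n$ converges to the Steiner length of $x_1,\dots,x_k$ in the norm $\rho_u$. Theorem 1 finishes the proof. ∎

## References

[AOSS] A. Asselah, I. Okada, B. Schapira, P. Sousi, Branching random walks and Minkowski sum of random walks, arXiv:2308.12948.

[ASS] A. Asselah, B. Schapira, P. Sousi, Capacity of the range of random walk on $\mathbb Z^d$, *Trans. Amer. Math. Soc.* 370 (2018).

[Bi] J. D. Biggins, Chernoff's theorem in the branching random walk, *J. Appl. Probab.* 14 (1977).

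[BDS] M. Bramson, R. Durrett, G. Swindle, Statistical mechanics of crabgrass, *Ann. Probab.* 17 (1989).

[CP] J. Černý, S. Popov, On the internal distance in the interlacement set, *Electron. J. Probab.* 17 (2012).

[Cr] D. A. Croydon, Random walk on the range of random walk, *J. Stat. Phys.* 136 (2009).

[CS] D. A. Croydon, D. Shiraishi, Scaling limit for random walk on the range of random walk in four dimensions, arXiv:2104.03459.

[DPR] A. Drewitz, A. Prévost, P.-F. Rodriguez, Geometry of Gaussian free field sign clusters and random interlacements, arXiv:1811.05970.

[DRS] A. Drewitz, B. Ráth, A. Sapozhnikov, On chemical distances and shape theorems in percolation models with long-range correlations, *J. Math. Phys.* 55 (2014).

[Du] R. Durrett, Oriented percolation in two dimensions, *Ann. Probab.* 12 (1984).

[HLPS] S. Hernández-Torres, X. Li, E. B. Procaccia, D. Shiraishi, Rotational invariance of chemical distance in low-intensity random interlacements, arXiv:2612.01051.

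[HPR] S. Hernández-Torres, E. B. Procaccia, R. Rosenthal, The chemical distance in random interlacements in the low-intensity regime, *Comm. Math. Phys.* 400 (2023); arXiv:2112.13390.

[JO] N. Jain, S. Orey, On the range of random walk, *Israel J. Math.* 6 (1968).

[KW] D. J. Kleitman, D. B. West, Spanning trees with many leaves, *SIAM J. Discrete Math.* 4 (1991).

[LL] G. F. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.

[LT] H. Lacoin, J. Tykesson, On the easiest way to connect $k$ points in the Random Interlacements process, arXiv:1206.4216.

[MP] P. Mörters, Y. Peres, *Brownian Motion*, Cambridge University Press, 2010.

[PoT] S. Popov, A. Teixeira, Soft local times and decoupling of random interlacements, *J. Eur. Math. Soc.* 17 (2015).

[PrT] E. B. Procaccia, J. Tykesson, Geometry of the random interlacement, *Electron. Commun. Probab.* 16 (2011).

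[RS] B. Ráth, A. Sapozhnikov, Connectivity properties of random interlacement and intersection of random walks, arXiv:1012.4711.

[Sh] D. Shiraishi, Graph distance and percolation dimension of three-dimensional Brownian motion, arXiv:2610.32137.

[SW] D. Shiraishi, S. Watanabe, Graph distance and effective resistance of the four-dimensional random walk trace, arXiv:2602.17076.

[Sz] A.-S. Sznitman, Vacant set of random interlacements and percolation, *Ann. of Math.* 171 (2010).
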